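# Homeomorphic 4-manifolds that are not related by surgery on any link of tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** Any two homeomorphic closed simply connected smooth 4-manifolds are related by a sequence of torus surgeries. We prove that in general these surgeries can be made neither simultaneous nor nullhomologous. In particular, a logarithmic transform of the K3 surface of multiplicity at least two is not the result of any sequence of surgeries on nullhomologous tori, which answers a question of Stern. The obstruction is a signed sum of Seiberg–Witten invariants. We prove its invariance using cyclic covers and SO(3) monopoles, with no gluing hypothesis.

## 1. Introduction

Manifolds are smooth, connected, oriented, and closed unless a boundary is mentioned. A *torus surgery*, or generalized logarithmic transform, removes an embedded $T^2\times D^2$ and reglues it by any diffeomorphism of $T^3$. *Surgery on a link* does this on finitely many disjoint tori at once. A torus is *essential* if its rational homology class is nonzero. A surgery on a link is *nullhomologous* if no component is essential.

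### What was known

Iwase [I] and Baykur–Sunukjian [BS] proved that simply connected 4-manifolds with the same Euler characteristic and signature are related by a sequence of torus surgeries. This answers Problem 12 of Stern [S]. Their sequences pass through manifolds with $S^1\times S^3$ and $S^2\times S^2$ summands, and the later tori exist only after the earlier surgeries. A classification modelled on the Lickorish–Wallace theorem needs more, and two questions remained.

1. Are homeomorphic simply connected 4-manifolds always related by surgery on one link of tori? This is condition (1′) of [BS].
2. Can a logarithmic transform on an essential torus always be obtained by a sequence of surgeries on nullhomologous tori? This is Problem 13 of [S]. Stern expected the answer to be no.

Nullhomologous surgeries do a great deal. They produce all knot surgeries [FS2] and infinitely many exotic rational surfaces [FS3], which led Fintushel and Stern to propose a classification scheme by surgery on tori. There is an elementary obstruction from $b_1$ to surgery on a link (see [AY]). To my knowledge, no obstruction to either question was known for homeomorphic simply connected manifolds.

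### What is new

Both questions have negative answers. Let $E(2)_p$ be the elliptic surface obtained from $K3=E(2)_1$ by a logarithmic transform of multiplicity $p\ge1$. It is homeomorphic to $K3$ for odd $p$, and to $3\mathbb{CP}^2\#19\overline{\mathbb{CP}}{}^2$ for even $p$.

**Theorem A.** *There is a smooth manifold $Y$ homeomorphic to $3\mathbb{CP}^2\#19\overline{\mathbb{CP}}{}^2$ such that no surgery on a link of tori in $Y$ yields $E(2)_p$, for any $p\geq 1$. In particular, the homeomorphic simply connected manifolds $Y$ and $E(2)_2$ are not related by surgery on any link of tori.*

There is no restriction here on the number of tori, their homology classes, or the gluing maps. By [I, BS], both manifolds arise by surgery on a link in one common manifold. So two rounds of surgery suffice, and one does not.

Write $\chi_h=(e+\sigma)/4$ and $c=2e+3\sigma$. For a spin$^c$ structure $\mathfrak s$, put $d(\mathfrak s)=(c_1(\mathfrak s)^2-c)/4$. If $b^+(X)>1$, choose a spin$^c$ structure $\mathfrak s_0$ and set
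$$\mathcal S(X)=\sum_{d(\mathfrak s)=0}(-1)^{(\mathfrak s-\mathfrak s_0)^2}\,SW_X(\mathfrak s),\qquad \mathfrak s-\mathfrak s_0\in H^2(X;\mathbb Z).$$
Changing $\mathfrak s_0$ or the homology orientation changes at most the overall sign. If $b_1(X)=0$, define
$$\mathfrak m(X)=|\mathcal S(X)|\,/\,|H_1(X;\mathbb Z)|.$$

**Theorem B.** *Suppose $b_1(X)=b_1(X')=0$ and $c(X)=\chi_h(X)-2\ge0$. If $X'$ is obtained from $X$ by a finite sequence of nullhomologous surgeries, then $\mathfrak m(X')=\mathfrak m(X)$.*

**Corollary C.** *If $p\neq q$, no sequence of nullhomologous surgeries turns $E(2)_p$ into $E(2)_q$. If $p\ge2$, no such sequence produces $E(2)_p$ from a connected sum of copies of $\mathbb{CP}^2$, $S^2\times S^2$ and $K3$, with either orientation.*

The second ingredient of Theorem A also gives an example of the kind asked for in Problem 7 of [S].

**Theorem D.** *There is an irreducible simply connected 4-manifold $Y_0$ with $b^+=3$ and $b^-=16$ such that neither $Y_0$ nor any of its blowups contains an essential torus of square zero.*

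These results do not decide whether every simply connected manifold arises from a standard connected sum by surgery on a link of possibly essential tori [FS3]. They also do not address Wall's one-stabilization problem.

### Method and sources

The main step is to show that $\mathcal S(Z)=0$ for the manifolds $Z$ with $b_1=1$ that occur in the torus surgery formula.

Sum rules of this kind for $b_1=0$ and $\chi_h-c\ge3$ were predicted by Mariño, Moore and Peradze [MMP]. They have been derived from the SO(3) monopole cobordism of Pidstrigach and Tyurin [PT], assuming either a multiplicity conjecture [FKLM] or a gluing hypothesis [FL2]. The difficulty lies with reducible solutions in the lower Uhlenbeck strata. Lemma 3.7 shows, in the setting we need, that these contribute nothing when their Seiberg–Witten invariants vanish. Its proof uses a finite-dimensional family of equations in place of gluing.

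We reach the line $\chi_h-c=2$ by passing to large cyclic covers, an idea familiar from the geography of irregular surfaces [P]. Theorem D combines the three disjoint nuclei of Gompf–Mrowka [GM] with the rational blowdown method of J. Park [Pa].

## 2. Results used

Let $\mathcal B^*_{\mathfrak s}\simeq\mathbb{CP}^\infty\times T^{b_1}$ be the space of gauge classes of Seiberg–Witten configurations with nonzero spinor, and let $U$ be its usual degree-two class. Call $\mathfrak s$ *null* if its moduli space represents zero in $H_*(\mathcal B^*_{\mathfrak s};\mathbb Q)$. In (F1)–(F4), assume $b^+>1$.

**(F1) Adjunction** [OS, §1]. If $X$ contains an essential torus $T$ of square zero, then every Seiberg–Witten invariant with a factor of $U$ inserted vanishes. Moreover, every basic class is orthogonal to $T$.

**(F2) Blowup** (see [OS, §3]). If all invariants of $X$ with a factor of $U$ vanish, then the basic spin$^c$ structures of $X\#\overline{\mathbb{CP}}{}^2$ are the extensions of those of $X$ with $c_1=K\pm e$. Both extensions have the same invariant as $K$.

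**(F3) Torus surgery** [MMS]. Let $\partial M=T^3$. For a primitive class $\gamma\in H_1(T^3)$, let $M_\gamma$ be the filling by $T^2\times D^2$ that kills $\gamma$. The $M_\gamma$ have homology orientations such that, for each spin$^c$ structure $\mathfrak k$ on $M$ that is trivial on $\partial M$, the sum $\sum_{\mathfrak s|_M=\mathfrak k}SW_{M_\gamma}(\mathfrak s)$ is a linear function of $\gamma$.

**(F4) Rational blowdown** [FS1, §8]. Let $X$ have simple type and contain a chain of spheres $(\Sigma,V,V')$ of squares $(-6,-2,-2)$ with simply connected complement. Suppose every basic class $K$ satisfies $K\cdot V=K\cdot V'=0$ and $|K\cdot\Sigma|\le4$. Then the rational blowdown is simply connected and has simple type. Its basic classes are the orthogonal projections, away from the chain, of those $K$ with $|K\cdot\Sigma|=4$.

**(F5) Orientations** [D, §3]. The determinant line of the anti-self-duality operator for a $U(2)$ bundle is orientable modulo determinant-one gauge transformations. A homology orientation and a splitting $L\oplus L'$ determine an orientation $o(L)$, using the complex orientation of the off-diagonal part. For two splittings of the same bundle,
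$$o(L_1)=(-1)^{(c_1(L_1)-c_1(L_2))^2}o(L_2).$$

We also use the generic metrics theorem and Uhlenbeck's gauge-fixing and removable singularity theorems, in the forms stated below.

## 3. A relation from SO(3) monopoles

Let $X$ have $b^+>1$, with $\chi_h$ a positive integer. Fix a spin$^c$ structure $\mathfrak s_0$ with spinor bundles $W^\pm$. Fix a Hermitian rank-two bundle $E$ such that $c_1(E)$ is odd on some embedded sphere. Put
$$\kappa=c_2(E)-\tfrac14c_1(E)^2,\qquad \Lambda=c_1(\mathfrak s_0)+c_1(E),$$
$$\delta=4\kappa-3\chi_h,\qquad n=\tfrac14(\Lambda^2-\sigma)-\kappa .$$
Thus $2\delta$ is the formal dimension of the instanton moduli space, and $n$ is the complex index of the Dirac operator on $W^+\otimes E$.

Let $E_\ell$ have the same determinant as $E$, with $c_2(E_\ell)=c_2(E)-\ell$. If $\mathfrak s=\mathfrak s_0\otimes L$, then $L\oplus(\det E\otimes L^{-1})\cong E_{\ell(\mathfrak s)}$, where
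$$\ell(\mathfrak s)=\kappa+\tfrac14(c_1(\mathfrak s)-\Lambda)^2. \tag{1}$$
Call $\mathfrak s$ *principal* if $\ell(\mathfrak s)=d(\mathfrak s)=0$.

**Theorem 3.1.** *Suppose that $\delta<0$, that $\delta+n=1$, and that every $\mathfrak s$ with $\ell(\mathfrak s)\ge0$ is principal or null. Then*
$$\sum_{\mathfrak s\ \mathrm{principal}}(-1)^{(\mathfrak s-\mathfrak s_0)^2}SW_X(\mathfrak s)=0 .$$

The proof occupies the rest of this section. Throughout, $\ell\ge0$.

### 3.1. The equations

Choose a generic metric. Then no $\mathfrak{su}(E_\ell)$ carries an anti-self-dual connection, by the generic metrics theorem ([DK, §4.3], and [KM, §2] for arbitrary $\pi_1$). Indeed:

- Flat connections are excluded by the sphere on which $c_1(E)$ is odd.
- Non-flat connections with holonomy in $O(2)$ are excluded because $b^+$ is positive with coefficients in every real line bundle. For a nontrivial line bundle it is at least $2\chi_h$.
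- All other solutions are cut out transversely, in dimension $2\delta-8\ell<0$.

Fix $r>4$, a spin$^c$ connection, and a smooth connection on $\det E$. Let $\mathcal C_\ell$ be the space of $L^r_1$ pairs $x=(A,\Phi)$, where $A$ is a unitary connection on $E_\ell$ with the given determinant and $\Phi$ is a section of $W^+\otimes E_\ell$. Let $\mathcal G_\ell$ be the group of $L^r_2$ unitary automorphisms with *constant* determinant. Define
$$\mathfrak F(A,\Phi)=\big(\rho(F_A^+)_0-(\Phi\Phi^*)_{00},\ D_A\Phi\big).$$
Here $\rho$ is Clifford multiplication. The subscript $0$ denotes the trace-free part on $E_\ell$, and $00$ denotes the part that is trace-free on both factors. We have
$$D_A^*D_A=\nabla_A^*\nabla_A+\rho(F_A^+)_0+R,\qquad \langle(\Phi\Phi^*)_{00}\Phi,\Phi\rangle\ge\tfrac14|\Phi|^4, \tag{2}$$
where $R$ is a fixed endomorphism of $W^+$. The inequality follows from the singular value decomposition of $\Phi$.

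A pair with $\Phi\ne0$ is *reducible* if $\Phi$ lies in $W^+\otimes L$ for an $A$-parallel line subbundle $L$. Otherwise it is *irreducible*, and its stabilizer is trivial.

A reducible pair is determined by a configuration $y=(A_L,\varphi)$ on $L$. The gauge classes of such pairs form $\mathcal B^*_{\mathfrak s}$, where $\mathfrak s=\mathfrak s_0\otimes L$. On them $\mathfrak F$ is the Seiberg–Witten map
$$f_{\mathfrak s}(y)=\big(\rho(2F_{A_L}^+-F^+_{\det E})-(\varphi\varphi^*)_0,\ D_{A_L}\varphi\big),$$
with the first component tensored by $\frac12\operatorname{diag}(1,-1)$. Let $M_{\mathfrak s}\subset \mathcal B^*_{\mathfrak s}$ be its zero set. There are no solutions with $\varphi=0$, since these would be anti-self-dual.

For a generic connection on $\det E$, every $M_{\mathfrak s}$ is regular. To see this, let $(\eta,\psi)$ annihilate the linearization in which that connection also varies. Varying it together with $A_L$ shows that $\psi$ is orthogonal to $\rho(a)\varphi$ for every imaginary 1-form $a$. So $\psi=0$ wherever $\varphi\ne0$, which is a dense set by unique continuation. Varying $\varphi$ then gives $\eta\varphi=0$, so $\eta=0$. We fix such a connection.

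### 3.2. Perturbations

Say that $x_i\in\mathcal C_\ell$ *converges weakly* to $x\in\mathcal C_{\ell'}$ if two conditions hold. First, the spinors are bounded in every $L^q$ with $q<\infty$. Second, there are bundle identifications off a finite set $\Pi$ under which $x_i\to x$ uniformly on compact subsets of $X\setminus\Pi$.

A *tame perturbation* with parameters $v\in\mathbb R^k$ is a collection of maps $P(v,x)$, one for each $\ell$, with values in the $L^r$ target of $\mathfrak F$, such that:

- **(T1)** $P$ is smooth and equivariant, has compact derivative, and vanishes when $\Phi=0$.
- **(T2)** For bounded $v$, the norm $\|P(v,x)\|_\infty$ is bounded independently of $x$ and $\ell$.
- **(T3)** If $v_i\to v$ and $x_i\to x$ weakly, then $P(v_i,x_i)\to P(v,x)$ in $L^r$.

We construct tame perturbations that take a prescribed value at a prescribed point. A *reference pair* $y=(A_y,\Phi_y)$ on a bundle $H$ is either an irreducible pair on some $E_m$, or a configuration with nonzero spinor on a line bundle. For $x=(A,\Phi)$, define
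$$g(x,y)=(\nabla^*\nabla+1)^{-1}\operatorname{tr}_{W^+}(\Phi\Phi_y^*)\ \in L^r_2(\operatorname{Hom}(H,E_\ell)),$$
where $\nabla$ is induced by $A$ and $A_y$. The same formula defines $h_y=g(y,y)\in L^r_2(\operatorname{End}H)$. We write $G=(d^*d+1)^{-1}$ for the scalar operator. It has a strictly positive kernel.

**Lemma 3.2.** *The Hermitian endomorphism $h_y$ is positive definite at every point.*

*Proof.* In rank one, $h_y=G|\Phi_y|^2>0$.

In rank two, write $h=h_y$ and $f=\operatorname{tr}_{W^+}(\Phi_y\Phi_y^*)\ge0$. Then $\operatorname{tr}h=G|\Phi_y|^2>0$. The least eigenvalue of $h$ is $\lambda=\frac12\operatorname{tr}h-|h_0|$, where $h_0$ is the trace-free part and $|\cdot|$ is the operator norm. This norm is Euclidean on trace-free Hermitian endomorphisms. Kato's inequality therefore gives, weakly,
$$(d^*d+1)\lambda\ge\tfrac12\operatorname{tr}f-|f_0|\ge0 .$$
So either $\lambda>0$ everywhere or $\lambda\equiv0$.

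In the second case $\ker h$ is a line subbundle. Let $e$ be a local unit section of it. Differentiating $he=0$ twice gives
$$0\le\langle fe,e\rangle=\langle(\nabla^*\nabla h)e,e\rangle=-2\sum_j\langle h\nabla_je,\nabla_je\rangle\le0 .$$
Hence $\ker h$ is parallel and is annihilated by $f$. Then $y$ is reducible, a contradiction. ∎

Put $u=u(x,y)=g(x,y)h_y^{-1}$. Three properties follow directly from the definition.

- $u(y,y)$ is the identity.
- If $x$ is reducible with spinor in $W^+\otimes L$, then $u$ has image in $L$.
- If $x$ is the reducible pair determined by a rank-one $y$, then $u$ is the inclusion of $L$.

Fix $\beta\in C_c^\infty(\mathbb R)$ with $\beta(1)=1$. Let $z=(\eta,\psi)$, where $\eta$ is a continuous Hermitian section of $\operatorname{End}_0W^+\otimes\operatorname{End}H$ and $\psi$ is a continuous section of $W^-\otimes H$. In rank two, take $\eta$ trace-free on $H$ as well. Define
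$$P_{y,z}(x)=\beta\big(\|\Phi\|_4^4/\|\Phi_y\|_4^4\big)\,\big((u\eta u^*)_0,\ u\psi\big).$$
This depends only on the gauge class of $(y,z)$. In either rank, with the identifications of §3.1,
$$P_{y,z}(y)=z. \tag{3}$$
In rank one, $P_{y,z}$ preserves the splitting at every reducible pair. It therefore restricts to a perturbation of each $f_{\mathfrak s}$.

**Lemma 3.3.** *$P_{y,z}$ is tame. So is a smooth finite-dimensional family of such maps, multiplied by a compactly supported function of the parameter.*

*Proof.* The isomorphism $\nabla^*\nabla+1:L^r_2\to L^r$ depends smoothly on the connections, and $L_2^r\subset C^0$ is compact. This gives (T1).

Kato's inequality gives $|g|\le G(|\Phi||\Phi_y|)$. Hence $\|u\|_\infty\le C_y\|\Phi\|_4$, with $C_y$ independent of $A$ and $\ell$. The cutoff $\beta$ then gives (T2).

Now let $x_i\to x$ weakly. The sections $g_i=g(x_i,y)$ are uniformly bounded. Pairing their defining equation with $g_i$ bounds $\|\nabla g_i\|_2$. Any weak local limit on $X\setminus\Pi$ is thus bounded, has derivative in $L^2$, and solves the defining equation of $g(x,y)$ off $\Pi$.

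In dimension four, cutoff functions supported in shrinking balls have derivatives tending to zero in $L^2$. So the limit lies in $L^2_1(X)$ and solves the equation on all of $X$. By uniqueness it equals $g(x,y)$. Rellich's theorem and the uniform bound give $g_i\to g(x,y)$ in $L^r$. Also $\|\Phi_i\|_4\to\|\Phi\|_4$, so (T3) holds. All the estimates are locally uniform in $(y,z)$. ∎

For irreducible $y$, put $Q_{y,z}=|\det u|^2P_{y,z}$. This is tame by the same proof, and $Q_{y,z}(y)=z$. Both $Q_{y,z}$ and its derivative vanish at every reducible pair.

Choose a countable set of pairs $(y_j,z_j)$ that is dense, in each level, among pairs with $y$ irreducible. Let $\mathcal Q$ be the Banach space $\ell^1$, where $(q_j)$ represents the perturbation
$$Q=\sum_j q_j\epsilon_jQ_{y_j,z_j}.$$
Choose $\epsilon_j>0$ so small that $\epsilon_jQ_{y_j,z_j}$ has sup norm at most $1$ everywhere, and its first $j$ derivatives have norm at most $1$ on the balls of radius $j$ in $\mathcal C_0,\dots,\mathcal C_j$. Then every $Q\in\mathcal Q$ is tame and vanishes to first order at reducible pairs. At any irreducible $x$, the values $Q(x)$ are dense in the target of $\mathfrak F$.

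### 3.3. Compactness and transversality

For a tame perturbation $P$, let $N_\ell$ be the space of pairs $(v,[x])$ with $x\in\mathcal C_\ell$ and $\mathfrak F(x)=P(v,x)$. No solution has $\Phi=0$, by (T1) and the choice of metric. Give
$$\overline N=\bigsqcup_{\ell\ge0}N_\ell\times\operatorname{Sym}^\ell X$$
the usual metrizable Uhlenbeck topology [DK, §4.4]. Convergence means that the parameters converge, that the curvature measures with their point masses converge, and that the pairs converge in $L^r_1$, up to gauge, on compact sets away from the limiting points.

**Lemma 3.4.** *The projection $\overline N\to\mathbb R^k$ is proper. Let $N_{\mathfrak s}\subset N_{\ell(\mathfrak s)}$ denote the reducible solutions of type $\mathfrak s$. The sets $R_{\mathfrak s}=N_{\mathfrak s}\times\operatorname{Sym}^{\ell(\mathfrak s)}X$ are closed and disjoint. Only finitely many $\ell$ and $\mathfrak s$ occur over a bounded set of parameters.*

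*Proof.* Take solutions with bounded parameters. Test the Weitzenböck formula (2) against $|\Phi|^{2m}\Phi$. By (T2),
$$\int|\Phi|^{2m}\big(|\nabla_A\Phi|^2+\tfrac14|\Phi|^4\big)\le C_m\int|\Phi|^{2m}\big(|\nabla_A\Phi|+|\Phi|^2\big).$$
So $\Phi$, and hence $F_A^+$, is bounded in every $L^q$, independently of $\ell$. The Chern–Weil formula now bounds both $\|F_A\|_2$ and $\ell$.

We continue as for instantons with bounded perturbations [K, §3]. After passing to a subsequence, every point outside a finite set $\Pi$ has a ball on which the curvature is small in $L^2$. On such a ball there is a Coulomb gauge in which the connection form $a$ is small in $L^2_1$ [U1]. It satisfies
$$d^*a=0,\qquad d^+a+(a\wedge a)^+=F_A^+ . \tag{4}$$
Since $a$ is small in $L^4$, equation (4) gives an interior $L^3_1$ bound. Bootstrapping gives interior $L^6_1$ and then $L^r_1$ bounds. The Dirac equation gives the same for $\Phi$. Patching gauges, a subsequence converges weakly in $L^r_{1,\mathrm{loc}}(X\setminus\Pi)$.

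The limit has finite energy. By [U2, Theorem 2.1], near each puncture it has a Coulomb gauge that is small in $L^2_1$ on the full ball. Equation (4) improves this to $L^r_1$. The limiting spinor lies in every $L^q$ and $D_A\Phi$ is bounded, so the spinor also extends in $L^r_1$.

By (T3), the extended pair solves the perturbed equation. Elliptic estimates then give strong local convergence off $\Pi$. Since $F^+$ does not concentrate, the Chern–Weil formula shows that the energy lost at each point is a nonnegative integer multiple of $8\pi^2$. These integers sum to the increase in $\ell$. This proves properness.

For reducible solutions, the $L^2$ curvature bound leaves only finitely many line bundles $L$. For fixed $L$, the $L^r$ bound on $F^+_{A_L}$ gives a global $L^r_1$ bound modulo gauge. So these solutions do not bubble, and their limits are reducible of the same type. ∎

Now replace $P$ by $P+Q$ with $Q\in\mathcal Q$. This does not change the reducible solutions. At an irreducible solution, the linearization that includes variations of $Q$ has closed and dense image, so it is onto.

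By the Sard–Smale theorem, for a residual set of $Q$ the irreducible parts $N_\ell^*$ are manifolds, and
$$\dim N^*_\ell=k+(2\delta-8\ell)+2(n+\ell)-1=k+1-6\ell . \tag{5}$$
The $-1$ accounts for the constant determinant allowed in $\mathcal G_\ell$. The manifold $N_0^*$ is oriented by (F5) and the complex orientation of the Dirac operator.

### 3.4. Counting ends

Take $k=0$ and $P=0$, with $Q$ generic, and call the resulting compact space $\overline M$. By (5), it consists of an oriented 1-manifold $M^*$ and the finitely many closed sets $R_{\mathfrak s}=M_{\mathfrak s}\times\operatorname{Sym}^{\ell(\mathfrak s)}X$.

We use sheaf cohomology with rational coefficients. Let $\nu_{\mathfrak s}$ be the image of the characteristic function $1_{\mathfrak s}$ of $R_{\mathfrak s}$ under
$$H^0(\overline M\setminus M^*)\xrightarrow{\ \partial\ }H^1_c(M^*)\xrightarrow{\ \int\ }\mathbb Q .$$
This is the signed count of the ends of $M^*$ at $R_{\mathfrak s}$. The constant function $1$ extends over $\overline M$, so
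$$\sum_{\mathfrak s}\nu_{\mathfrak s}=0. \tag{6}$$

The next lemma is the simplest case of the top-level calculation of [FL1].

**Lemma 3.5.** *For principal $\mathfrak s$ we have $\nu_{\mathfrak s}=\pm(-1)^{(\mathfrak s-\mathfrak s_0)^2}SW_X(\mathfrak s)$, where the sign $\pm$ is independent of $\mathfrak s$.*

*Proof.* Let $x\in M_{\mathfrak s}$, with splitting $E=L\oplus L'$. Its stabilizer is the circle $\operatorname{diag}(1,e^{i\theta})$. The deformation operator at $x$ is the sum of the Seiberg–Witten operator, which is invertible, and a normal operator.

The normal operator acts on forms with values in $\operatorname{Hom}(L,L')$ and on spinors with values in $L'$. It is complex linear, and the stabilizer acts with weight one. Its complex index is $\delta+n=1$.

A neighbourhood of $x$ in $\overline M$ is therefore $\phi^{-1}(0)/S^1$. Here $\phi$ is an equivariant Kuranishi map from a ball in $\mathbb C^{m+1}$ to $\mathbb C^m$, transverse to zero away from the origin. On a small sphere of generic radius, its zeros modulo $S^1$ are the zeros of a section of $\mathcal O(1)^{\oplus m}$ over $\mathbb{CP}^m$. With the complex orientation, they count to $1$.

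To compare orientations, deform the spinor to zero in the linearization. The homology orientation and the complex orientations just used give $o(L)$ on the anti-self-duality operator, up to a universal convention. They give the complex orientation on the Dirac operator. By (F5), $x$ thus contributes its Seiberg–Witten sign times $(-1)^{c_1(L)^2}$, up to a common sign. ∎

It remains to treat null $\mathfrak s$. We first realize a nullhomology of $M_{\mathfrak s}$ inside a family of reducible solutions.

**Lemma 3.6.** *Let $\mathfrak s$ be null. There is a tame perturbation $P$ over some $\mathbb R^k$, vanishing over an open ball $B$ about $0$, with the following property. If $\omega$ generates $H^k_c(B)$, then the class $\omega\times1\in H^k_c(B\times M_{\mathfrak s})$ maps to zero in $H^k_c(N_{\mathfrak s})$ under extension by zero.*

*Proof.* The inclusion $M_{\mathfrak s}\subset\mathcal B^*_{\mathfrak s}$ extends over a finite complex $K\supset M_{\mathfrak s}$ in which $M_{\mathfrak s}$ is rationally nullhomologous. Embed $K$ in some $\mathbb R^m$, smoothly on $M_{\mathfrak s}$, and let $O$ be an open neighbourhood retracting onto $K$.

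Smoothing relative to $M_{\mathfrak s}$ gives a smooth map $y:O\to\mathcal B^*_{\mathfrak s}$ with $y(t)=t$ for $t\in M_{\mathfrak s}$. We use $L^2_4$ configurations for this map, so that $f_{\mathfrak s}(y(t))$ is a continuous section.

Choose $\zeta\in C_c^\infty(O)$ equal to $1$ on $K$. Choose a smooth function $\theta$ on $\mathbb R$ that vanishes on $(-\infty,\frac12]$ and has $\theta(1)=1$. For $v=(t,\lambda,\xi)\in\mathbb R^m\times\mathbb R\times\mathbb R^q=\mathbb R^k$, set
$$P(v,x)=\theta(\lambda)\Big(\zeta(t)\,P_{y(t),\,f_{\mathfrak s}(y(t))}(x)+\sum_{j=1}^q\xi_jP_{y_j,z_j}(x)\Big).$$
The rank-one data $(y_j,z_j)$ are chosen below. This perturbation is tame, and it vanishes over a small ball $B$ about $0$.

Let $\Gamma$ be the compact set consisting of the points

- $((t,1,0),\,y(t))$ for $t\in K$;
- $((t,\lambda,0),\,t)$ for $t\in M_{\mathfrak s}$ and $0\le\lambda\le1$;
- $((\lambda t,0,0),\,t)$ for $t\in M_{\mathfrak s}$ and $0\le\lambda\le1$.

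All these points lie in $N_{\mathfrak s}$. For the first kind this follows from (3). For the other two kinds the perturbation is zero. The second and third kinds give a homotopy from the cycle $\{0\}\times M_{\mathfrak s}$ to the copy of $M_{\mathfrak s}$ in $K$. Hence this cycle is rationally nullhomologous in $\Gamma$.

Consider the equation on $\mathbb R^k\times\mathcal B^*_{\mathfrak s}$ that defines $N_{\mathfrak s}$. It is regular at the points of $\Gamma$ where $\theta=0$, because $M_{\mathfrak s}$ is regular. At any other point of $\Gamma$, (3) provides finitely many $(y_j,z_j)$ whose $\xi$-derivatives span the cokernel. Regularity is an open condition and $\Gamma$ is compact, so one finite list works on all of $\Gamma$.

The regular part $\mathcal U$ of $N_{\mathfrak s}$ is thus an open subset containing $\Gamma$ and $B\times M_{\mathfrak s}$. It is a manifold of dimension $k+d(\mathfrak s)$, oriented by the Seiberg–Witten determinant line.

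Under Poincaré duality $H_c^k(\mathcal U)\cong H_{d(\mathfrak s)}(\mathcal U)$, the class $\omega\times1$ corresponds to a multiple of $[\{0\}\times M_{\mathfrak s}]=0$. So it vanishes in $H^k_c(\mathcal U)$, and hence in $H^k_c(N_{\mathfrak s})$. ∎

**Lemma 3.7.** *If $\mathfrak s$ is null, then $\nu_{\mathfrak s}=0$ for a residual set of $Q\in\mathcal Q$.*

*Proof.* Take $P$ from Lemma 3.6, which does not depend on $Q$. Choose $Q$ generic both for $\overline M$ and for the space $\overline N$ defined by $P+Q$.

Let $\mathcal R\subset\overline N$ be the closed set of all reducible points, and put $J=\overline N\setminus(N_0^*\cup\mathcal R)$. The set $J$ is the union of the spaces $N_\ell^*\times\operatorname{Sym}^\ell X$ with $\ell\ge1$. By (5), it has a locally finite stratification by manifolds of dimension at most $k+1-2\ell\le k-1$. Therefore
$$H^k_c(J)=H_c^{k+1}(J)=0 .$$
The long exact sequences for closed subsets now define a homomorphism
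$$\varepsilon:\ H^k_c(\mathcal R)\xleftarrow{\ \cong\ }H^k_c(\overline N\setminus N_0^*)\xrightarrow{\ \partial\ }H^{k+1}_c(N_0^*)\xrightarrow{\ \int\ }\mathbb Q .$$
Each of these maps commutes with extension by zero from the part of $\overline N$ over $B$.

That part is the product $B\times\overline M$. Normalizing $\int_B\omega=1$, we obtain $\varepsilon(\omega\times1_{\mathfrak s})=\pm\nu_{\mathfrak s}$.

On the other hand, $R_{\mathfrak s}$ is open and closed in $\mathcal R$ by Lemma 3.4. On $R_{\mathfrak s}$, the class $\omega\times1_{\mathfrak s}$ is the pullback of the class in Lemma 3.6 under the proper projection $R_{\mathfrak s}\to N_{\mathfrak s}$. It is therefore zero, and so $\nu_{\mathfrak s}=0$. ∎

*Proof of Theorem 3.1.* Choose $Q$ so that Lemma 3.7 applies to each of the finitely many null structures that occur. Then combine (6) with Lemma 3.5. ∎

## 4. A vanishing theorem for $b_1=1$

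**Proposition 4.1.** *Let $Z$ have $b^+>1$ and $b_1\le1$, and contain an essential torus of square zero. Suppose that $\chi=\chi_h(Z)$ and $c=c(Z)\ge0$ satisfy*
$$\chi-c>6+3\sqrt{2(\chi+c+1)} .$$
*Then $\mathcal S(Z)=0$.*

*Proof.* We may assume that some spin$^c$ structure on $Z$ has $d=0$. Let $K$ be its first Chern class. By the index formula, $\chi$ is then an integer and all formal dimensions are even.

By Gauss's theorem on sums of three triangular numbers, there are positive integers $\mu_1,\mu_2,\mu_3$ such that, with $\mu_4=1$,
$$\sum_{i=1}^4\binom{\mu_i}{2}=\chi+c+1 .$$
They satisfy $\sum\mu_i\le4+3\sqrt{2(\chi+c+1)}$.

Let $X=Z\#4\overline{\mathbb{CP}}{}^2$. Let $\mathfrak s_0$ be the extension of the chosen structure with $c_1(\mathfrak s_0)=K+\sum e_i$. Take $E=\underline{\mathbb C}\oplus L'$ with $c_1(L')=\sum\mu_ie_i-K$. This class is odd on the fourth exceptional sphere. We have
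$$\Lambda=\sum(\mu_i+1)e_i,\qquad 4\kappa=\sum\mu_i^2-c,\qquad\sigma(X)=c-8\chi-4 .$$
Consequently
$$\delta=\sum\mu_i^2-c-3\chi=2-(\chi-c)+\sum\mu_i<0,$$
$$n=2\chi-\tfrac12\sum(\mu_i^2+\mu_i),\qquad \delta+n=\sum\binom{\mu_i}2-c-\chi=1 .$$

Since $b_1\le1$, the even-degree cohomology of $\mathcal B^*_{\mathfrak s}$ is spanned by powers of $U$. So (F1) shows that every $\mathfrak s$ on $X$ with $d(\mathfrak s)>0$ is null.

By (F2), a structure that is not null has $c_1(\mathfrak s)=K'+\sum\epsilon_ie_i$, where $K'$ is basic on $Z$, $K'^2=c$ and $\epsilon_i=\pm1$. Formula (1) gives
$$4\ell(\mathfrak s)=\sum\big(\mu_i^2-(\mu_i+1-\epsilon_i)^2\big).$$
This is zero if every $\epsilon_i=1$, and negative otherwise. Thus Theorem 3.1 applies, and by (F2) its sum is $\pm\mathcal S(Z)$. ∎

The next lemma is a form of the mod $p$ equality theorem for free actions [N]. We include a proof, since we need it when $b_1>0$.

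**Lemma 4.2.** *Let $\pi:\widetilde Z\to Z$ be a regular cover of odd prime degree $p$, with $b^+(Z)>1$. Then $\mathcal S(\widetilde Z)\equiv\pm\mathcal S(Z)\pmod p$.*

*Proof.* Use $\pi^*\mathfrak s_0$ as the base structure on $\widetilde Z$. The deck group has odd order, so it preserves the homology orientation. Non-invariant spin$^c$ structures therefore contribute a multiple of $p$.

Choose a generic metric and perturbing form on $Z$, and pull them back. By transfer, the real Chern class of an invariant structure $\tilde{\mathfrak s}$ is pulled back from a rational class on $Z$. So we may assume that no invariant structure has solutions with zero spinor.

Fix an invariant $\tilde{\mathfrak s}$ with $d(\tilde{\mathfrak s})=0$. At a fixed point of the deck group in $\mathcal B^*_{\tilde{\mathfrak s}}$, a generator has a unique lift to the spinor bundle that preserves the configuration. By uniqueness this lift has order $p$, so the configuration descends to $Z$. Hence the fixed solutions are exactly the points of the $M_{\mathfrak s}$ with $\pi^*\mathfrak s=\tilde{\mathfrak s}$. These structures have $d(\mathfrak s)=0$, since $d(\pi^*\mathfrak s)=p\,d(\mathfrak s)$.

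At a fixed solution, the invariant part of the linearization is the linearization on $Z$, which is invertible. Each other isotypic part is a complex operator, obtained from that linearization by twisting with a flat line bundle. It therefore has index zero.

A small equivariant finite-rank perturbation, vanishing on the fixed locus, makes these parts invertible. The remaining zeros form a compact set on which the action is free. A further small equivariant perturbation makes them regular, and they contribute a multiple of $p$.

Invertible complex operators contribute the sign $+1$ in the complex orientation. Deforming the spinor to zero compares this orientation with the standard one. The difference depends only on the homology orientations and on the Dirac index on $Z$, which equals $\chi_h(Z)$ whenever $d(\mathfrak s)=0$. So, with one overall sign,
$$SW_{\widetilde Z}(\tilde{\mathfrak s})\equiv\pm\sum_{\pi^*\mathfrak s=\tilde{\mathfrak s}}SW_Z(\mathfrak s)\pmod p .$$
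Finally $(\pi^*a)^2=pa^2\equiv a^2\pmod2$, so the signs in the two sums $\mathcal S$ agree. ∎

**Theorem 4.3.** *Let $Z$ have $b_1=1$, $b^+>1$ and $0\le c(Z)<\chi_h(Z)$, and contain an essential torus of square zero. Then $\mathcal S(Z)=0$.*

*Proof.* Let $Z_p$ be the $p$-fold cyclic cover defined by a generator of $H^1(Z;\mathbb Z)$. Since $b_1(Z)=1$, the finitely generated module $H=H_1(Z;\mathbb C[t^{\pm1}])$ satisfies $H/(t-1)H=0$. So $H$ is torsion, and $H/(t-\alpha)H=0$ for all but finitely many $\alpha$. It follows that $b_1(Z_p)=1$ for all large primes $p$.

A component of the preimage of the torus is an essential torus of square zero in $Z_p$. Both $\chi_h$ and $c$ are multiplied by $p$. For $Z_p$, the left side of the inequality in Proposition 4.1 thus grows like $p$, while the right side grows like $\sqrt p$.

Hence $\mathcal S(Z_p)=0$ for all large primes $p$. By Lemma 4.2, all these primes divide $\mathcal S(Z)$. ∎

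## 5. Proofs of Theorem B and Corollary C

Torus surgery preserves $e$ and $\sigma$. So every closed manifold in the proof of Theorem B has $c=\chi_h-2\ge0$ and $b^+=2\chi_h-1+b_1\ge3$.

**One torus.** Let $M$ be the exterior of a rationally nullhomologous torus in such a manifold with $b_1=0$. Then $b_1(M)=1$, and the map
$$\phi:H_1(\partial M)\to H_1(M)/\mathrm{Tors}\cong\mathbb Z$$
is nonzero.

Every basic structure on a filling $M_\gamma$ is trivial on $T^2\times D^2$. This is automatic if the core torus is not essential, and follows from (F1) if it is.

Fix a structure on $M$ that is trivial on the boundary, and use an extension of it as $\mathfrak s_0$ on each $M_\gamma$. For basic $\mathfrak s$, both $c_1(\mathfrak s)$ and $\mathfrak s-\mathfrak s_0$ lift to $H^2(M,\partial M)$. Their squares therefore depend only on $\mathfrak s|_M$. Summing (F3) with these signs shows that $\mathcal S(M_\gamma)$ is a linear function of $\gamma$.

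Suppose $\gamma$ is primitive and $\phi(\gamma)=0$. Then $b_1(M_\gamma)=1$. A nonzero multiple of $\gamma$ bounds a 2-chain in $M$. Capping it with meridian discs gives a cycle with nonzero intersection with the core torus, so that torus is essential. By Theorem 4.3, $\mathcal S(M_\gamma)=0$.

The linear function $\mathcal S(M_\gamma)$ is thus a constant multiple of $\phi(\gamma)$. When $\phi(\gamma)\ne0$, we also have
$$|H_1(M_\gamma)|=|H_1(M)/\langle\gamma\rangle|=|\phi(\gamma)|\cdot|\mathrm{Tors}\,H_1(M)| .$$
So $\mathfrak m(M_\gamma)$ takes the same value on all fillings with $b_1=0$.

**A link.** Let $M$ be the exterior of $k$ rationally nullhomologous tori in a manifold with $b_1=0$. Then $H_1(M;\mathbb Q)\cong\mathbb Q^k$. A filling $\gamma=(\gamma_1,\dots,\gamma_k)$ has $b_1=0$ exactly when the determinant $D(\gamma)$ of the images of the $\gamma_i$ is nonzero.

Let $\gamma$ and $\gamma'$ be two such fillings. For each $j$, the expressions
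$$D(\gamma''_1,\dots,\gamma''_j,\gamma_{j+1},\dots,\gamma_k),\qquad D(\gamma''_1,\dots,\gamma''_j,\gamma'_{j+1},\dots,\gamma'_k)$$
are nonzero multihomogeneous polynomials in $\gamma''$. Choose primitive classes $\gamma''_i$ at which none of them vanishes.

We can then pass from $\gamma$ to $\gamma''$ to $\gamma'$, changing one slope at a time, through fillings with $b_1=0$. At each step, filling the other $k-1$ boundary components gives a manifold with $b_1=1$ and $\phi\ne0$. The one-torus case shows that $\mathfrak m$ does not change.

**A sequence.** Removing $k$ rationally nullhomologous tori raises $b_1$ by $k$, and filling lowers it by at most $k$. So a nullhomologous surgery never lowers $b_1$. Since $b_1(X')=0$, every intermediate manifold has $b_1=0$. The link case applies at each step, which proves Theorem B. ∎

*Proof of Corollary C.* The basic classes of $E(2)_p$ are $(p-1-2j)f$ for $0\le j<p$, where $f$ is the reduced multiple fibre. Each has invariant $1$ [FS1]. Since $f^2=0$,
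$$\mathfrak m(E(2)_p)=p. \tag{7}$$
A connected sum as in the statement with $(b^+,b^-)=(3,19)$ is either $K3$, or splits into two summands with $b^+>0$. So it has $\mathfrak m=1$ or $\mathfrak m=0$. Theorem B gives both claims. ∎

The obstruction is nontrivial in infinitely many homeomorphism types. For each $\chi_h\ge4$ there is a simply connected symplectic manifold with $c=\chi_h-2$ whose only basic classes are $\pm K$ [FPS]. It has
$$\mathfrak m=|1+(-1)^{\chi_h+K^2}|=2 .$$
So nullhomologous surgeries cannot produce it from a connected sum of copies of $\mathbb{CP}^2$ and $\overline{\mathbb{CP}}{}^2$.

## 6. Proofs of Theorems D and A

We construct a manifold whose basic classes span a maximal positive definite subspace. A *fishtail* means a nodal fibre of a genus-one Lefschetz fibration. It is an immersed sphere of square zero with one positive double point.

### 6.1. Three disjoint configurations in K3

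Let $a,b$ be curves meeting once on a torus with a marked point. The relation $(t_a^3t_b)^3=1$ in $SL_2(\mathbb Z)$ can be rewritten as
$$t_a^3\,t_b^3\,t_{a'}^3\,t_{b'}^3=1,\qquad a'=t_b^{-2}(a),\quad b'=t_b^{-1}(a).$$
The curves $a'$ and $b'$ also meet once.

Place one copy of this word over each hemisphere of $S^2$. The result is a genus-one Lefschetz fibration with 24 critical points. Its total space is $K3$, and the marked point gives a section of square $-2$.

Over an annulus $\mathcal A$ around the equator, the fibration is a product and the section is constant. Choose disjoint discs $\Delta_a,\Delta_b\subset S^2$, each crossing $\mathcal A$ in one strip. The disc $\Delta_a$ contains three critical values in each hemisphere, all with vanishing cycle $a$. The same holds for $\Delta_b$ with $b$.

Let $\gamma_1,\gamma_2$ be parallel core circles of $\mathcal A$, with $\gamma_1$ north of $\gamma_2$. Put
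$$T_1=b\times\gamma_1,\qquad T_2=a\times\gamma_2 .$$

In $\Delta_a$ choose three disjoint arcs. The first starts at a southern critical value, crosses $\mathcal A$ once, and runs through the three northern critical values. The other two join the remaining southern critical values to $\gamma_2$ from the south.

The matching spheres over the first arc form a chain $(S_1,V_1,V_1')$ of $(-2)$-spheres. Over $\mathcal A$ we build $S_1$ from a parallel copy of $a$. It then misses $T_2$ and meets $T_1$ once. The other two arcs carry thimbles with boundary on $T_2$.

Do the same in $\Delta_b$, with north and south exchanged. This gives a chain $(S_2,V_2,V_2')$ that misses $T_1$, with $S_2$ meeting $T_2$ once. It also gives two thimbles with boundary on $T_1$. We use only curves that avoid the marked point, so all these surfaces miss the section.

Each thimble has framing $-1$ relative to the product framing of its torus. So for $i=1,2$, a thin neighbourhood of $T_i$ and its two thimbles is a genus-one Lefschetz fibration over a disc, with fibre $T_i$ and two fishtails. The sphere $S_i$ meets this neighbourhood in a section.

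For the third configuration, let $S_3$ be the section of $K3$, and let $T_3$ be a regular fibre. Merge the three northern critical values of type $a'$ into an $I_3$ fibre. Let $V_3$ be its component that meets $S_3$, and let $V_3'$ be another component. As fishtails, use two of the northern fibres of type $b'$.

We now have three pairwise disjoint configurations. The $i$th consists of a chain $(S_i,V_i,V_i')$ of $(-2)$-spheres and two disjoint fishtails in the class $[T_i]$. With suitable orientations, each fishtail meets $S_i$ once positively and misses $V_i$ and $V_i'$.

Blow up the six double points, with exceptional classes $e_i,e_i'$. Smooth the intersections of $S_i$ with the proper transforms of its two fishtails. This gives an embedded sphere $\Sigma_i$ with
$$[\Sigma_i]=[S_i]+2[T_i]-2e_i-2e_i',\qquad \Sigma_i^2=-2+4-8=-6 .$$
So $K3\#6\overline{\mathbb{CP}}{}^2$ contains three disjoint chains $C_i=(\Sigma_i,V_i,V_i')$ of type $(-6,-2,-2)$.

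### 6.2. The complement is simply connected

The meridian $g_i$ of $\Sigma_i$ generates the fundamental group of the lens space around $C_i$. Hence $g_1,g_2,g_3$ normally generate the fundamental group of the complement of the chains.

Take a regular fibre over a southern point outside $\mathcal A\cup\Delta_a\cup\Delta_b$. It meets the chains in a single point of $\Sigma_3$. Southern thimbles for $a'$ and $b'$ can be chosen to miss all three chains, and they kill the fundamental group of the punctured fibre. So $g_3=1$. Putting $C_3$ back therefore does not change the fundamental group.

Now work in the complement of $C_1\cup C_2$. Every loop in a regular fibre over a point outside $\mathcal A\cup\Delta_a\cup\Delta_b$ is nullhomotopic, by the $a'$ and $b'$ thimbles in that hemisphere.

For a further parallel copy $b''$ of $b$, the torus $b''\times\gamma_1$ meets $C_1\cup C_2$ in one point of $\Sigma_1$. Thus $g_1$ is conjugate to the commutator of the two generators of this punctured torus. The generator $b''$ can be pushed north out of $\mathcal A$, so it is nullhomotopic. Hence $g_1=1$. The same argument, pushing south, gives $g_2=1$.

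### 6.3. Conclusion

*Proof of Theorem D.* Let $Y_0$ be the result of rationally blowing down all three chains. It is simply connected, with $b^+=3$ and $b^-=19+6-9=16$.

The basic classes of $K3\#6\overline{\mathbb{CP}}{}^2$ are $\sum_i(\pm e_i\pm e_i')$. They are orthogonal to every $V_i$ and $V_i'$. Their pairing with $\Sigma_i$ is $\pm4$ when the signs of $e_i$ and $e_i'$ agree, and $0$ otherwise. By three applications of (F4), the basic classes of $Y_0$ are
$$\pm k_1\pm k_2\pm k_3,$$
with independent signs, where $k_i$ is the projection of $e_i+e_i'$ orthogonal to $C_i$.

The diagonal entry for $\Sigma_i$ in the inverse intersection matrix of $C_i$ is $-3/16$. So
$$k_i^2=-2+4^2\cdot\tfrac3{16}=1 .$$
The three configurations are disjoint, so $k_i\cdot k_j=0$ for $i\ne j$. The $k_i$ therefore span a positive definite subspace of dimension $3=b^+$.

By (F2), each $k_i$ also lies in the span of the basic classes of any blowup of $Y_0$. By (F1), an essential torus of square zero in $Y_0$ or in a blowup would be orthogonal to $k_1,k_2,k_3$. Their orthogonal complement is negative definite, so there is no such torus.

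Finally, suppose $Y_0$ splits as a connected sum. Its invariants are nonzero, so one summand has $b^+=0$. If that summand had $b_2>0$, two basic classes would have a difference of square $-4$. All nonzero differences here have positive square. So that summand is a homotopy sphere, and $Y_0$ is irreducible. ∎

*Proof of Theorem A.* Put $Y=Y_0\#3\overline{\mathbb{CP}}{}^2$. Its intersection form is odd with $(b^+,b^-)=(3,19)$. By Freedman's theorem, $Y$ is homeomorphic to $3\mathbb{CP}^2\#19\overline{\mathbb{CP}}{}^2$. It has $\chi_h=2$ and $c=0$.

Fix an exceptional class $e$. The basic structures of $Y$ occur in pairs with Chern classes $K\pm e$ and equal invariants. The two members of a pair differ by $e$, which has odd square. Their terms in $\mathcal S(Y)$ cancel, so $\mathfrak m(Y)=0$.

By Theorem D, every surgery on a link of tori in $Y$ is nullhomologous. By Theorem B, every simply connected result of such a surgery has $\mathfrak m=0$. By (7), it is not $E(2)_p$. Surgery on a link is reversible, so $Y$ cannot be obtained from $E(2)_p$ in this way either. ∎

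## References

- **[AY]** A. Akhmedov, S.-K. Yeung, *Torus surgery constraints and intermediate covers of the Cartwright–Steger surface*, arXiv:2610.06442.
- **[BS]** R. İ. Baykur, N. Sunukjian, *Round handles, logarithmic transforms, and smooth 4-manifolds*, J. Topol. 6 (2013); arXiv:1009.0514.
- **[D]** S. Donaldson, *The orientation of Yang–Mills moduli spaces and 4-manifold topology*, J. Differential Geom. 26 (1987).
- **[DK]** S. Donaldson, P. Kronheimer, *The Geometry of Four-Manifolds*, Oxford, 1990.
- **[FKLM]** P. Feehan, P. Kronheimer, T. Leness, T. Mrowka, *PU(2) monopoles and a conjecture of Mariño, Moore, and Peradze*, Math. Res. Lett. 6 (1999).
- **[FL1]** P. Feehan, T. Leness, *PU(2) monopoles. II*, J. Reine Angew. Math. 538 (2001).
- **[FL2]** P. Feehan, T. Leness, *The SO(3) monopole cobordism and superconformal simple type*, Adv. Math. 356 (2019).
- **[FPS]** R. Fintushel, J. Park, R. Stern, *Rational surfaces and symplectic 4-manifolds with one basic class*, Algebr. Geom. Topol. 2 (2002).
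- **[FS1]** R. Fintushel, R. Stern, *Rational blowdowns of smooth 4-manifolds*, J. Differential Geom. 46 (1997).
- **[FS2]** R. Fintushel, R. Stern, *Knots, links, and 4-manifolds*, Invent. Math. 134 (1998).
- **[FS3]** R. Fintushel, R. Stern, *Pinwheels and nullhomologous surgery on 4-manifolds with $b^+=1$*, Algebr. Geom. Topol. 11 (2011).
- **[GM]** R. Gompf, T. Mrowka, *Irreducible 4-manifolds need not be complex*, Ann. of Math. 138 (1993).
- **[I]** Z. Iwase, *Dehn surgery along a torus $T^2$-knot. II*, Japan. J. Math. 16 (1990).
- **[K]** P. Kronheimer, *Four-manifold invariants from higher-rank bundles*, J. Differential Geom. 70 (2005).
- **[KM]** P. Kronheimer, T. Mrowka, *Embedded surfaces and the structure of Donaldson's polynomial invariants*, J. Differential Geom. 41 (1995).
- **[MMP]** M. Mariño, G. Moore, G. Peradze, *Superconformal invariance and the geography of four-manifolds*, Comm. Math. Phys. 205 (1999).
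- **[MMS]** J. Morgan, T. Mrowka, Z. Szabó, *Product formulas along $T^3$ for Seiberg–Witten invariants*, Math. Res. Lett. 4 (1997).
- **[N]** N. Nakamura, *Mod $p$ equality theorem for Seiberg–Witten invariants under $\mathbb Z_p$-actions*, Tokyo J. Math. 37 (2014).
- **[OS]** P. Ozsváth, Z. Szabó, *Higher type adjunction inequalities in Seiberg–Witten theory*, J. Differential Geom. 55 (2000).
- **[P]** R. Pardini, *The Severi inequality $K^2\ge4\chi$ for surfaces of maximal Albanese dimension*, Invent. Math. 159 (2005).
- **[Pa]** J. Park, *Simply connected symplectic 4-manifolds with $b_2^+=1$ and $c_1^2=2$*, Invent. Math. 159 (2005).
- **[PT]** V. Pidstrigach, A. Tyurin, *Localisation of the Donaldson's invariants along Seiberg–Witten classes*, arXiv:dg-ga/9507004.
- **[S]** R. Stern, *Will we ever classify simply-connected smooth 4-manifolds?*, Clay Math. Proc. 5 (2006); arXiv:math/0502164.
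- **[U1]** K. Uhlenbeck, *Connections with $L^p$ bounds on curvature*, Comm. Math. Phys. 83 (1982).
- **[U2]** K. Uhlenbeck, *The Chern classes of Sobolev connections*, Comm. Math. Phys. 101 (1985).
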